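# Large-degree asymptotics of the Gromov–Witten invariants of projective spaces in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-degree asymptotics of the primary Gromov–Witten invariants of $\mathbb P^N$ for every $N\ge3$ and every genus, with incidence conditions in arbitrary positive proportions. The dependence on the genus is universal. In particular we prove Zinger's conjecture on rational space curves. We also prove the genus-zero $d^{-7/2}$ law for homogeneous spaces of Picard rank one.

## 1. Introduction

Let $\mathrm{GW}_{g,d}(n)$ be the genus $g$, degree $d$ invariant of $\mathbb P^N$ with $n_a$ insertions of $H^a$ for $2\le a\le N$, where
$$\sum (a-1)n_a=(N+1)d+(N-3)(1-g).$$
It is the virtual number of curves meeting $n_a$ general linear spaces of codimension $a$. Write $n!=\prod n_a!$.

**Previous results.** Norbury [N] found the large-degree asymptotics of invariants of $\mathbb P^N$ with a fixed number of stationary descendants. For curve counts the number of insertions grows with $d$, and precise asymptotics were known only for the plane. Di Francesco and Itzykson [DI] conjectured that for $N=2$
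$$\mathrm{GW}_{g,d}(n)/n!\sim a_g\,b^d\,d^{(5g-7)/2}.$$
Tian and Wei [TW] proved this for $g\le1$, building on [DI] and on work of Zinger. Guo, Tian and Xu [GTX] recently proved it for all $g$, and list $\mathbb P^3$ as future work. These proofs use the fact that for $\mathbb P^2$ the WDVV equations reduce to one ODE, equivalent to a positive recursion.

For $N\ge3$, exponential upper bounds are known [Z2], as they are for all homogeneous spaces [LLYZ, I]. Zinger [Z1, Conjecture 2.4] conjectured that the genus-zero numbers of $\mathbb P^3$ have an exponential growth rate. He noted that even a lower bound is elusive, because the recursion has mixed signs. Tian and Wei [TW, §1] predicted asymptotic expansions for general targets, with a growth rate independent of the genus.

**New results.** Put
$$\Delta=\Big\{(\nu_3,\dots,\nu_N)\in\mathbb R_{>0}^{N-2}:\sum(a-1)\nu_a<N+1\Big\},\qquad
c_g=\frac{\langle\tau_0^3\tau_2^{3g}\rangle_g}{(3g)!\;2^{(5g+1)/2}\,\Gamma\big(\frac{5g+1}2\big)}>0 .$$
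The brackets are Witten–Kontsevich intersection numbers. For example, $c_0=1/\sqrt{2\pi}$, $c_1=1/48$ and $c_2=7/(4320\sqrt{2\pi})$.

**Theorem A.** *Let $N\ge3$. There are real analytic functions $S$ and $A>0$ on $\Delta$, with negative definite Hessian $S''$, such that for every $g\ge0$*
$$\frac{\mathrm{GW}_{g,d}(n)}{n!}=c_g\,A(\nu)^{g-1}\sqrt{\frac{\det(-S''(\nu))}{(2\pi d)^{N-2}}}\;d^{(5g-7)/2}\,e^{dS(\nu)}\big(1+O(d^{-1/2})\big).$$
*This holds as $d\to\infty$, uniformly for $\nu=(n_3,\dots,n_N)/d$ in compact subsets of $\Delta$. The last factor has a complete expansion in powers of $d^{-1/2}$, and in powers of $d^{-1}$ if $g=0$.*

*If fixed stationary descendants $\tau_{m_1}(\mathrm{pt}),\dots,\tau_{m_k}(\mathrm{pt})$ are also inserted, with $n_2$ adjusted to the dimension constraint, then the leading term is multiplied by $d^k\prod p_{m_i}(\nu)$. The functions $p_m$ are positive, analytic and independent of $g$.*

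This confirms the prediction of Tian and Wei for projective spaces in all directions $\nu\in\Delta$, with half-integer powers in positive genus as for $\mathbb P^2$. It also gives parameter-free limits. For instance, in $\mathbb P^3$,
$$\mathrm{GW}_{0,d}(n)\,\mathrm{GW}_{2,d}(n)\big/\mathrm{GW}_{1,d}(n)^2\longrightarrow \frac{28}{15\pi}.$$
Theorem A does not cover the boundary of $\Delta$, for example counts through points only.

**Corollary (Zinger's conjecture).** *For $\mathbb P^3$ and integers $0<\beta\le2\alpha$, the limit*
$$\lim_{d\to\infty}\left(\frac{\mathrm{GW}_{0,\alpha d}\big(2\beta d,(2\alpha-\beta)d\big)}{((2\alpha+\beta)d)!}\right)^{1/d}$$
*exists and is nonzero.*

**Theorem B.** *Let $X=G/P$ have Picard rank one and dimension at least $3$. Let $\gamma$ be a combination, with positive coefficients, of all Schubert classes of codimension at least $2$. There are real constants $x_*$, $a_0>0$, $a_1,\dots$ such that*
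$$\sum_k\frac1{k!}\langle\gamma^{\otimes k}\rangle_{0,d}\sim e^{-dx_*}d^{-7/2}(a_0+a_1d^{-1}+\cdots).$$

**Theorem C.** *At every point of every analytic continuation of the big quantum cohomology of $\mathbb P^N$, multiplication by the Euler field has distinct eigenvalues.*

**Method.** A partial trace of WDVV has terms of only one sign, and it bounds the Hessian of the potential (§3). The flow of the Perron–Frobenius idempotent then shows that the real singularity is a fold (§4). The same trace identity excludes competing singularities (§5). Theorem C follows from the positivity of local braids (§6), and allows us to pass to all genera (§7).

The use of Perron–Frobenius theory in quantum cohomology is familiar from [GGI]. For $\mathbb P^2$, Guzzetti [Gu2] described the singularity as a degeneration of the map from canonical to flat coordinates. The use of Givental's formula in §7 follows the strategy of [GTX].

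## 2. Notation and positivity

In §§2–5, $X=G/P$ has Picard rank one, dimension $N\ge3$, ample generator $H$ and $c_1=rH$. Let $V=H^*(X,\mathbb C)$, with Poincaré pairing $\eta$. Let $e_a$ be the Schubert basis, $|a|$ the codimension of $e_a$, and $e_{\bar a}$ the dual Schubert class. The classes $H$, $L$ (a line) and $\mathrm{pt}$ serve as their own indices.

Write $t=t_0+xH+\gamma$ with $\gamma=\sum_{|a|\ge2}t_ae_a$. The genus-zero potential is
$$F_0=\frac16\int_Xt^3+\Phi,\qquad \Phi=\sum_{d\ge1,\,n}\mathrm{GW}_{0,d}(n)\,e^{dx}\prod_{|a|\ge2}\frac{t_a^{n_a}}{n_a!}.$$
Subscripts on $\Phi$ denote derivatives, and $K$ denotes various positive constants. The coefficients of $\Phi$ are nonnegative by Kleiman transversality. The dimension constraint gives $n_a\le Kd$.

In each genus $|\mathrm{GW}_{g,d}(n)|/n!\le K^d$, also with fixed descendant insertions [I, Theorem 1.1]. So the potentials $F_g$ converge on a connected open set that contains $t=0$ and, for each $\gamma$, all $t$ with $\operatorname{Re}x\ll0$.

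For $\gamma>0$ (all $t_a>0$), let $x_*(\gamma)$ be the abscissa of convergence of $\Phi$ in $x$. It is nonincreasing in each $t_a$, and concave in $(\log t_a)$ by Hölder's inequality. Put $|\gamma|=\sum|t_a|e_a$ and
$$\mathcal D=\{t:\ |\gamma|>0,\ \operatorname{Re}x<x_*(|\gamma|)\},\qquad \mathcal D_+=\{t\in\mathcal D\text{ real}:\gamma>0\}.$$

Let $W(t)$ be the Hessian of $F_0$, viewed as an $\eta$-self-adjoint operator. Thus $We_a=\sum_bW_a^be_b$ with $W_a^b=\partial_a\partial_{\bar b}F_0$. Then $W1=t$, and $C_\xi=\partial_\xi W$ is quantum multiplication by $\xi$.

Let $\mu e_a=(|a|-N/2)e_a$; this operator is skew-adjoint. By homogeneity, quantum multiplication by the Euler field is
$$U=(rH\cup)+W+[W,\mu].\tag{1}$$
WDVV says that the $C_\xi$ commute with each other, and hence with $U$.

We use (1) to define $U$ as a function on the space $\mathcal S$ of all self-adjoint operators $W$. If $C\in\mathcal S$ commutes with $U$ and $\varphi$ is holomorphic near the spectrum of $U$, then
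$$\partial_C\operatorname{tr}\varphi(U)=\operatorname{tr}\big(\varphi'(U)(C+[C,\mu])\big)=\operatorname{tr}\big(\varphi'(U)C\big).\tag{2}$$

**Lemma 1.** *(a) For $1\le i,j\le N$, the series $\partial_{H^i}\partial_{H^j}\Phi$ has nonzero terms in every large degree $d$.*

*(b) If $X=\mathbb P^N$ and $d\ge N$, then $\mathrm{GW}_{0,d}(n)>0$ whenever the dimension constraint holds.*

*Proof.* Let $\Sigma\subset X$ be a smooth rational curve of degree $d$ with normal bundle $\bigoplus_{j=1}^{N-1}\mathcal O(m_j)$, $m_j\ge0$. Let $J_1,\dots,J_k$ be subsets of $\{1,\dots,N-1\}$ such that each $j$ lies in exactly $m_j+1$ of them. Choose distinct points $q_1,\dots,q_k\in\Sigma$.

Since $H$ is very ample, we can choose $|J_i|+1$ hyperplane sections through $q_i$ whose common tangent space maps isomorphically onto $\bigoplus_{j\notin J_i}\mathcal O(m_j)_{q_i}$. A section of $\mathcal O(m_j)$ with $m_j+1$ zeros vanishes. So $(\Sigma,q_1,\dots,q_k)$ is a transverse isolated intersection point of the corresponding divisors on $\overline M_{0,k}(X,d)$. These divisors move in base-point-free systems. Hence
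$$\langle H^{|J_1|+1},\dots,H^{|J_k|+1}\rangle_{0,d}>0 .$$

(a) Attaching lines to a very free curve and smoothing gives embedded very free curves of every large degree [K, II.3 and II.7]. For these all $m_j\ge1$. So $J_1,J_2$ may be arbitrary, with the remaining $J_i$ singletons.

(b) For a general $\Sigma$ of degree $d\ge N$, the $m_j$ differ by at most one [S]. Order them decreasingly. Take the first $\sum(m_j+1)$ terms of the periodic sequence $1,\dots,N-1,1,\dots$ and cut them into consecutive blocks $J_i$ of the required lengths. ∎

## 3. The Hessian is bounded

Let $C$ be any operator commuting with $U$. Compose $[U,C]=0$ with the projection onto $\mathbb C1\oplus\mathbb CH$ and take the trace. By (1),
$$r\,\eta(CH^2,L)=\sum_{|a|\le1<|b|}\Big((|b|-|a|-1)\,W_a^bC_b^a+(|b|-|a|+1)\,W_b^aC_a^b\Big).\tag{3}$$
Every entry of $W(t)$ that occurs here with a nonzero coefficient is a power series in $e^x$ and $\gamma$ with nonnegative coefficients. The pair $(a,b)=(H,L)$ contributes the term $(N-1)\Phi_{LL}C_H^L$.

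**Lemma 2.** *For $\gamma>0$, the number $x_*(\gamma)$ is finite and the series $W$ converges at $x=x_*(\gamma)$. If $X=\mathbb P^N$ and $t_2=1$, then*
$$t_L\Phi_{LL}\le K\quad\text{for }x\le x_*(\gamma),\tag{4}$$
*with $K$ independent of $\gamma$.*

*Proof.* Write $[\varphi]$ for the series $\Phi$ with its $(d,n)$ term multiplied by $\varphi(d,n)$. Take $C=C_H$ in (3). For $x<x_*$,
$$(N-1)\Phi_{LL}\,[d^3]\le r\,\partial_H\partial_{H^2}\partial_L\Phi\le K[d^2n_L]\le K[d^3].\tag{5}$$
So $\Phi_{LL}$ is bounded. It is a nonzero series in $e^x$ without constant term, so $x_*<\infty$. For $\mathbb P^N$, the second expression in (5) is at most $K[d^3]/(t_2t_L)$ with $K$ depending only on $N$. This gives (4).

Now let $x_*-1\le x<x_*$, so that $\Phi_{LL}$ is also bounded below. By (5) and Cauchy–Schwarz, $[d^3]\le K[d^3]^{1/2}[d\,n_L^2]^{1/2}$. Hence
$$[d^3]\le K[d\,n_L^2]\le 2K[d\,n_L(n_L-1)]+K[d].$$
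The finitely many degrees with $d^2<2K$ contribute a bounded amount, so $K[d]\le\frac12[d^3]+O(1)$. Therefore $\partial_x\Phi_{HH}\le K\partial_x\Phi_{LL}+K$, and $\Phi_{HH}$ is bounded. Finally, every $\Phi_{ab}$ is at most $K\Phi_{HH}$. ∎

## 4. The real singularity is a fold

Suppose $u$ is a simple eigenvalue of $U$. Its eigenvector $f$ is not isotropic, so we may normalize $\eta(f,f)=1$. Put
$$\ell=\eta(f,\cdot),\qquad \ell_a=\ell(e_a),\qquad h=\ell(1),\qquad \Pi=f\otimes\ell .$$
Since $\mu f\in f^\perp$, we can also define
$$v=(u-U)^{-1}\mu f\in f^\perp,\qquad \kappa=\eta(v,1).$$
All these are locally holomorphic functions of $W\in\mathcal S$. If $C\in\mathcal S$ commutes with $U$, then $Cf=cf$ for some $c$. Differentiating $Uf=uf$ gives
$$\partial_Cu=c,\qquad \partial_Cf=(C-c)v.\tag{6}$$
In particular $\partial_\Pi u=1$, $\partial_\Pi f=-v$ and $\partial_\Pi h=-\kappa$.

Define $T:\mathcal S\to V$ by $T(W)=W1$. Through $T$ we regard $t_0,x,\gamma$ as functions on $\mathcal S$.

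**Proposition 3.** *Let $t_*=x_*(\gamma_*)H+\gamma_*$ with $\gamma_*>0$, and let $W_*=W(t_*)$. There are a simple eigenvalue $u$ of $U(W_*)$ and a complex submanifold $M\subset\mathcal S$ through $W_*$, of dimension $\dim V$, with the following properties.*

1. *The tangent vectors of $M$ commute with $U$. At $W_*$ all $\ell_a\ge0$, and $\ell_H>0$, $h=0$, $\kappa>0$, $\ker d(T|_M)=\mathbb C\Pi$.*
2. *The function $x_*$ extends holomorphically near $\gamma_*$, and $\operatorname{Re}x_*(\gamma)\ge x_*(|\gamma|)$.*
3. *There are coordinates $(w,t_0,\gamma)$ on $M$ in which*
$$x=x_*(\gamma)-w^2,\qquad h=\sqrt{2\kappa\ell_H}\;w+O(w^2).$$
*At $w=0$, the covector $\ell$ is conormal to $\{x=x_*(\gamma)\}$. For $t\in\mathcal D$ near $t_*$, the operator $W(t)$ is the point of $M$ with $w=\sqrt{x_*(\gamma)-x}$.*

*Proof.* By *the ray* we mean $\{xH+\gamma_*:x<x_*(\gamma_*)\}$.

**Step 1: the eigenvalue.** On $\mathcal D_+$ the matrix $C_H$ is nonnegative. It is irreducible: repeated cup product with $H$ leads from $1$ to every Schubert class and from there to $\mathrm{pt}$, and $\Phi_{H,\mathrm{pt},\mathrm{pt}}>0$ leads back to $1$. It is primitive because $\Phi_{HHL}>0$. Both inequalities come from Lemma 1.

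Let $f$ be its positive Perron–Frobenius eigenvector, with $\eta(f,f)=1$. Pairing $C_Hf$ with $1$ shows that the eigenvalue is $\ell_H/h$. Since $U$ commutes with $C_H$, we have $Uf=uf$. Differentiating $u=\eta(f,Uf)$ gives $\partial_xu=\ell_H/h$.

Off a discrete subset of the ray, the eigenvalues of $U$ are analytic and have locally constant multiplicities. By (2), the derivative of each is the mean of the eigenvalues of $C_H$ on its generalized eigenspace. By primitivity this mean has modulus less than $\ell_H/h$, unless that space is $\mathbb Cf$.

So $u$ minus the spectral radius of $U|_{f^\perp}$ is strictly increasing along the ray. It tends to $0$ as $x\to-\infty$, where $U$ becomes nilpotent. Thus $u$ is positive and simple at $W_*$. Consequently $u$ and $f$ extend holomorphically near $W_*$ in $\mathcal S$.

At $W_*$ we have $\ell_a\ge0$ and $\ell\neq0$. Evaluating $\ell\circ U=u\ell$ on $1$, $\mathrm{pt}$ and $L$ gives
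$$r\ell_H=uh+\sum_{|a|\ge2}(|a|-1)t_a\ell_a,\qquad u\ell_{\rm pt}\ge N\Phi_{\mathrm{pt},L}\,\ell_H,\qquad u\ell_L\ge r\ell_{\rm pt}.$$
Hence $\ell_H,\ell_{\rm pt},\ell_L>0$. In particular $\mu f\ne0$, so $v\ne0$.

**Step 2: the manifold.** Let $\phi_\sigma$ be the local flow of the vector field $-\Pi$ on $\mathcal S$ near $W_*$, and fix a small $\sigma_0>0$. On the submanifold $W(\mathcal D)$ we have $\Pi=C_{hf}$. So the field is tangent to $W(\mathcal D)$, where it moves $t$ by $\dot t=-hf$.

Start at a point of the ray close to $t_*$. By continuity $f$ remains the Perron–Frobenius vector, so all coordinates of $t$ decrease. Also $\gamma$ stays close to $\gamma_*$. So for $0\le\sigma\le\sigma_0$ the trajectory stays over a compact subset of $\mathcal D_+$.

Let the starting point tend to $t_*$. Dominated convergence gives $\phi_\sigma(W_*)=W(t(\sigma))$, where $t(\sigma)$ is coordinatewise nonincreasing and $\dot x=-h\ell_L$. The analytic function $h\ge0$ of $\sigma$ is not identically zero. Otherwise $t(\sigma)$, and therefore $\phi_\sigma(W_*)$, would be constant, although $\Pi\neq0$. Thus $t(\sigma)\in\mathcal D_+$ for $\sigma>0$.

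Let $B$ be a small complex ball about $t(\sigma_0)$, and put $M=\phi_{-\sigma_0}(W(B))$. This manifold contains $W_*$. It coincides with $W(\mathcal D)$ near $W(t)$ for each $t$ on the ray close to $t_*$. By the identity theorem, $\Pi$ is tangent to $M$ and all tangent vectors of $M$ commute with $U$. By (6), on $M$ we have
$$dT(\Pi)=hf,\qquad \ell\circ dT=h\,du.\tag{7}$$

**Step 3: $T|_M$ has corank one.** We claim that $dT:\ker du\to f^\perp$ is an isomorphism at $W_*$, where $\ker du$ is taken in the tangent space of $M$. The two spaces have the same dimension.

Take $C(0)\in\ker du$, and put $C(\sigma)=d\phi_\sigma C(0)$ and $\xi(\sigma)=C(\sigma)1$. Since $u\circ\phi_\sigma=u-\sigma$, the vector $C(\sigma)$ stays in $\ker du$. For $\sigma>0$ it is tangent to $W(\mathcal D)$, so it equals $C_\xi$. By (6),
$$-\dot\xi=\partial_{C_\xi}(hf)=\eta(v,\xi)f+hC_\xi v.$$
On $\mathcal D_+$, positivity gives $\Phi_{HHH}\,\ell_L\le\ell(C_HH)=\ell_H^2/h$. All third derivatives of $\Phi$ are at most $K\Phi_{HHH}$. Hence $h\|C_\xi\|\le K\|\xi\|$, and so $\|\dot\xi\|\le K\|\xi\|$. If $\xi(0)=0$, Gronwall's inequality gives $\xi\equiv0$, hence $C\equiv0$. This proves the claim.

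By Pringsheim's theorem $W(t)$ is singular at $t_*$, so $T|_M$ is not locally invertible at $W_*$. By (7), $h(W_*)=0$.

Since $\ell_H\ne0$, the functions $(u,t_0,\gamma)$ are coordinates on $M$ near $W_*$. In these coordinates
$$\partial x/\partial u=h/\ell_H,\tag{8}$$
and $\partial/\partial u=\Pi$ wherever $h=0$. The decomposition $H=\ell_Hf+(H-\ell_Hf)$ gives
$$C_H=\frac{\ell_H}{h}\,\Pi+C',\tag{9}$$
where $C'$ is holomorphic on $M$ by the claim.

**Step 4: the zero of $h$ is simple.** Parametrize the ray by $\epsilon=u(W_*)-u>0$. Then $h\asymp\epsilon^m$ for some integer $m\ge1$, and $\partial_x=-(\ell_H/h)\partial_\epsilon$. On real vectors consider the form
$$Q(\xi,\zeta)=\partial_x^2\partial_\xi\partial_\zeta\Phi+\sum_{|a|\ge2}\xi_a\zeta_a\Phi_{HHa}/t_a .$$
It is positive semidefinite, because
$$Q(\xi,\xi)=\Big[d^2\Big(d\,\xi_H+\sum_{|a|\ge2} n_a\xi_a/t_a\Big)^2\Big].$$
By (9),
$$Q=\partial_x\Big(\frac{\ell_H}h\,\ell\otimes\ell\Big)+O(\epsilon^{-m}).$$

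Choose a real vector $\xi_*$ with $\eta(v,\xi_*)\ne0$ at $W_*$, and put $\xi=\xi_*-\ell(\xi_*)f$. Then $\ell(\xi)=0$, while $(\partial_\epsilon\ell)(\xi)\to\eta(v,\xi_*)\neq0$. Therefore
$$Q(\xi,\xi)=O(\epsilon^{-m}),\qquad Q(H,H)=O(\epsilon^{-2m-1}),\qquad |Q(H,\xi)|\asymp\epsilon^{-2m}.$$
Cauchy–Schwarz gives $4m\le3m+1$. So $m=1$ and $\kappa>0$.

**Step 5: normal form.** By (8) and the Morse lemma with parameters, there is a coordinate $w$, positive on the ray, with
$$x=\hat x(t_0,\gamma)-w^2,\qquad h=\sqrt{2\kappa\ell_H}\,w+O(w^2).$$
Here $\hat x$ is holomorphic, and real for real arguments. The statement about the conormal follows from (7).

Setting $w=\sqrt{\hat x-x}$ defines a local section of $T$ which agrees with $W(t)$ near a point of the ray. So for $(t_0,\gamma)$ near $(0,\gamma_*)$, the two agree for $x$ near $x_*(\gamma_*)$ with $\operatorname{Re}x<\min(\operatorname{Re}\hat x,x_*(|\gamma|))$.

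The $x$-derivative of the section is unbounded at $\hat x$. Hence $\operatorname{Re}\hat x\ge x_*(|\gamma|)$. For real arguments Pringsheim's theorem forces equality. So $\hat x$ is independent of $t_0$ and extends $x_*$. ∎

## 5. There are no competing singularities

By Proposition 3, $\Phi_{HH}$ is continuous on $\{\gamma>0,\ x\le x_*(\gamma)\}$. By Dini's theorem its series converges locally uniformly there. So $W$ extends continuously to the smooth boundary $\{|\gamma|>0,\ \operatorname{Re}x=x_*(|\gamma|)\}$ of $\mathcal D$.

**Proposition 4.** *Let $t^\circ=xH+\gamma$ be a point of this boundary, and let $t_*=(\operatorname{Re}x)H+|\gamma|$. Suppose that $t_a^\circ>0$ for $|a|=2$, and that $|\Phi_{LL}(t^\circ)|<\Phi_{LL}(t_*)$. Then $W$ extends holomorphically across $t^\circ$.*

*Proof.* Let $\ell$ be the covector of Proposition 3 at $t_*$. The outward conormal at $t^\circ$ is $\operatorname{Re}\ell^\circ$, where
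$$\ell^\circ(1)=0,\qquad \ell^\circ_H=\ell_H,\qquad \ell^\circ_a=\ell_a|t_a^\circ|/t_a^\circ\quad(|a|\ge2).$$
Let $C^\circ$ be the operator with entries $(C^\circ)_a^b=\ell^\circ_a\ell^\circ_{\bar b}$.

Identity (3) holds for the pair $(W(t_*),\Pi)$, with all terms nonnegative. Replace this pair by $(W(t^\circ),C^\circ)$. The left side keeps its modulus. No term on the right grows in modulus, and the term $(N-1)\Phi_{LL}\ell_H^2$ strictly shrinks. So (3) fails for the new pair, and
$$[U(t^\circ),C^\circ]\ne0.\tag{10}$$

Thus the boundary is noncharacteristic for WDVV, and we can adapt Zerner's extension argument [Ze]. Choose affine coordinates $y_0=\ell^\circ(t-t^\circ),y_1,y_2,\dots$ centred at $t^\circ$. By the symmetry of third derivatives, $\partial_{y_0}W$ equals $(\partial_{y_0}^3F_0)\,C^\circ$ plus a fixed linear function of the $\partial_{y_j}W$ with $j\ge1$. By (10), one entry of the equation $[U,\partial_{y_0}W]=0$ can be solved for $\partial_{y_0}^3F_0$. Hence, in $\mathcal D$ near $t^\circ$,
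$$\partial_{y_0}W=\sum_{j\ge1}B_j(W)\,\partial_{y_j}W,$$
where the linear maps $B_j(W)$ are holomorphic near $W(t^\circ)$.

The Cauchy–Kovalevskaya majorants give $\varepsilon,\delta>0$ with the following property. If Cauchy data on $y_0=0$ are holomorphic on the unit polydisc and stay within $\varepsilon$ of $W(t^\circ)$, then the Taylor series of the solution converges on the polydisc of radius $\delta$. The system is invariant under translations and dilations of $y$. So data on a polydisc of radius $\rho$ give convergence in radius $\delta\rho$.

Locally $\mathcal D$ is defined by $\operatorname{Re}y_0+O(|y|^2)<0$. For small $\rho$ it therefore contains $\{y_0=-\rho^{3/2},\ |y_j|<\rho\}$, and on this set $W$ is within $\varepsilon$ of $W(t^\circ)$. Since $\delta\rho>\rho^{3/2}$, the Taylor series of $W$ at the centre of this set converges near $t^\circ$. ∎

## 6. Proof of Theorem C

Let $X=\mathbb P^N$. The braid group acts by mutations on full exceptional collections, whose objects we take up to shift. It acts compatibly on their K-theory classes, taken up to sign. Let $\mathcal B$ be a Beilinson collection of $N+1$ consecutive line bundles. We use two known results.

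**(F1)** [GR, B; see also P]. Every mutation of $\mathcal B$ consists of vector bundles. For each adjacent pair $(E,F)$ in it, the evaluation map $\operatorname{Hom}(E,F)\otimes E\to F$ is surjective. The left mutation of the pair is $(E',E)$, where $E'$ is the kernel.

**(F2)** [D, Gu1; GGI, §§2.6, 4 and Theorem 5.0.1]. Suppose $U$ has simple eigenvalues $u_i$, and let $\vartheta$ be a generic phase. The flat Dubrovin connection then has a distinguished basis of asymptotically exponential solutions. It is unique up to signs and is ordered by $\operatorname{Im}(e^{-\mathrm i\vartheta}u_i)$.

Under parallel transport in $(t,\vartheta)$ this basis is constant, except when two adjacent eigenvalues exchange order. It then undergoes a left or a right mutation, according to the sense in which their difference turns. At $t=0$ the Gamma-integral structure identifies it, compatibly with mutations, with the K-classes of a mutation of $\mathcal B$.

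**Lemma 5.** *No nonempty word $\beta$ in left mutations fixes, up to signs, the ordered K-classes of a mutation $\mathcal E=\alpha\mathcal B$.*

*Proof.* Suppose $\beta$ fixes them. Then $\alpha^{-1}\beta\alpha\mathcal B$ consists of vector bundles with the same classes as $\mathcal B$. These are line bundles, so the collection is $\mathcal B$. Thus $\beta\mathcal E=\mathcal E$.

Write $E\preceq F$ if $F$ is a quotient of a direct sum of copies of $E$. This relation is transitive. It is also antisymmetric on exceptional bundles. Indeed, if $E\preceq F\preceq E$, then some composite $E\to F\to E$ is nonzero, hence invertible. So $E$ is a summand of the indecomposable bundle $F$, and $E\cong F$.

By (F1), a left mutation replaces $(E,F)$ by $(E',E)$ with $E'\prec E\prec F$. It strictly lowers two entries of the collection and leaves the others unchanged. So $\beta\mathcal E\neq\mathcal E$, a contradiction. ∎

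Suppose now that $U$ has a multiple eigenvalue at some point of an analytic continuation. The spectrum is simple at $t=0$, so the locus of simple spectrum is dense and connected. Take a small disc through the given point which otherwise lies in this locus. After a finite base change the eigenvalues are holomorphic in the disc coordinate $\zeta$, and
$$u_i-u_j=b_{ij}\,\zeta^{m_{ij}}(1+O(\zeta)),\qquad b_{ij}\ne0,\quad m_{ij}\ge0 .$$
At least one $m_{ij}$ is positive.

Choose $\vartheta$ so that no $e^{-\mathrm i\vartheta}b_{ij}$ is real, and go around a small circle in $\zeta$. Pairs with $m_{ij}=0$ never exchange order. Pairs with $m_{ij}>0$ do, and $\arg(u_i-u_j)$ has positive derivative throughout. The $u_i$ are local coordinates, so a $C^1$-small perturbation of the loop makes the exchanges occur one at a time.

Reversing the loop if necessary, (F2) shows that the distinguished basis changes by a nonempty word in left mutations. But the loop is contractible in the domain of the flat connection, so the basis returns to itself up to signs. This contradicts Lemma 5. ∎

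## 7. Higher genus

We keep $X=\mathbb P^N$. Where $U$ has simple spectrum, let $f_0,\dots,f_N$ be orthonormal eigenvectors and put $h_i=\eta(f_i,1)$. Let $R(z)=\mathrm{id}+R_1z+\cdots$ be the unique solution of
$$[R_{j+1},U]=(j+\mu)R_j.$$
Its coefficients are holomorphic functions of $W$ on this locus.

The Givental–Teleman theorem [Gi, T], in the form given in [PPZ], expresses $\partial_x^kF_g$ for $2g-2+k>0$ as a finite sum over stable graphs of genus $g$ with $k$ legs. Graphs are weighted by $1/|\mathrm{Aut}|$, and their vertices are labelled by indices $i$.

- Each leg carries $R^{-1}(\psi)H$.
- Each edge carries a series in the two $\psi$-classes, with coefficients polynomial in the $R_j$.
- A vertex of genus $g'$, valence $k'$ and label $i$ contributes
$$\sum_{m\ge0}\frac{h_i^{2-2g'-k'-m}}{m!}\int_{\overline M_{g',k'+m}}\prod(f_i\text{-components of its insertions}).$$
The $m$ extra points carry $\psi\,(1-R^{-1}(\psi)1)=\psi^2R_11+O(\psi^3)$.

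At a regular point of $W(t)$ with simple spectrum, the vectors $h_if_i$ are the primitive idempotents, so all $h_i\ne0$. By Theorem C, the graph sum therefore continues $\partial_x^kF_g$ holomorphically to the whole domain of convergence of $F_0$, and across the boundary points of Proposition 4.

Now consider the fold. By (2), the flow of $\Pi$ preserves all eigenvalues other than $u$. These are distinct at $t(\sigma_0)\in\mathcal D_+$ by Theorem C. Since $u$ is simple, $U(W_*)$ has simple spectrum. By a dimension count, the tangent space of $M$ is spanned by the spectral projectors, which $dT$ maps to the vectors $h_if_i$. Take $f_0=f$. Proposition 3 then shows that only $h_0=h$ vanishes at $W_*$.

The graph sum is thus meromorphic on $M$, with poles only along $h=0$. A vertex integral vanishes unless $m\le3g'-3+k'$. So a vertex contributes a pole of order at most $5g'-5+2k'$, which is a positive number. Summing over vertices, a graph with $e$ edges has pole order at most $5g-5+2k-e$.

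The top pole therefore comes from the single vertex with label $0$ and $m=3g-3+k$. Where $h=0$ we have $1\in f^\perp$, and $[R_1,U]=\mu$ gives
$$\eta(f,R_11)=\eta\big(f,\mu(U-u)^{-1}1\big)=\eta(v,1)=\kappa .$$
Hence
$$\partial_x^kF_g=\frac{\langle\tau_0^k\tau_2^{3g-3+k}\rangle_g}{(3g-3+k)!}\cdot\frac{\ell_H^k\,\kappa^{3g-3+k}}{h^{5g-5+2k}}\,(1+O(h)).\tag{11}$$

Let $A(\gamma)$ be the value of $\kappa^{1/2}\ell_H^{-5/2}$ at $w=0$. For $k=3$, Proposition 3 turns (11) into a convergent expansion
$$\partial_x^3F_g=\sum_{j\ge0}b_{g,j}(\gamma)\,(x_*(\gamma)-x)^{(j-5g-1)/2},\qquad b_{g,0}=\Gamma\big(\tfrac{5g+1}2\big)\,c_gA^{g-1}.\tag{12}$$
The coefficients are holomorphic in $\gamma$. For $g=0$, (12) follows directly from (9), so it holds for every $X$ of §2.

**Stationary descendants.** Put $P_0=\mathrm{pt}$, and define $P_m\in V$ by $\eta(P_m,\cdot)=\langle\!\langle\tau_{m-1}(\mathrm{pt}),\cdot\rangle\!\rangle_0$. The genus-zero topological recursion relation reads $dP_{m+1}=dW\cdot P_m$. So the $P_m$ continue holomorphically wherever $W$ does, and also to $M$.

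At $t_0=0$ we have $P_{m+1}=\int_{-\infty}^xC_HP_m\,dx$. So at $t_*$ all components of $P_m$ are nonnegative, and the $H$-component is positive for $m\ge1$. The value $p_m$ of $\ell(P_m)/\ell_H$ at $W_*$ is therefore positive.

By the descendant–ancestor relation [KM], an insertion $\tau_m(\mathrm{pt})$ adds a leg carrying $R^{-1}(\psi)\sum_j\psi^jP_{m-j}$. Positive powers of $\psi$ on a leg lower the pole order. Thus $\partial_x^3\langle\!\langle\prod_{i=1}^k\tau_{m_i}(\mathrm{pt})\rangle\!\rangle_g$ has the same leading singularity as $\prod p_{m_i}\cdot\partial_x^{k+3}F_g$. It is a series in $e^x$, because $H\cup\mathrm{pt}=0$.

## 8. Extraction of coefficients

We use the standard transfer theorem [FS, Chapter VI]. Suppose a series in $e^x$ continues slightly beyond its half-plane of convergence, except for a horizontal slit starting at $x_*$ modulo $2\pi\mathrm i$. Then a term $(x_*-x)^{-\alpha}$ of its local expansion contributes $e^{-dx_*}d^{\alpha-1}/\Gamma(\alpha)$ to the asymptotic expansion of the coefficient of $e^{dx}$. The Hankel contour proof is uniform in compact families.

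**Proof of Theorem B.** By Lemma 1(a), $\Phi_{LL}$ has nonzero terms in two consecutive degrees. So Proposition 4 applies at $x_*+\mathrm i\theta$ for all $\theta\notin2\pi\mathbb Z$. Transfer (12) with $g=0$ and divide by $d^3$. The terms with $j$ odd are holomorphic and do not contribute. ∎

**Proof of Theorem A.** Put $t_0=0$, $t_2=1$ and $t_a=e^{s_a}$ for $a\ge3$. This loses no information, since $n_2$ is determined by $d,n_3,\dots,n_N$. The function $\lambda(s)=-x_*(\gamma)$ is convex and real analytic on $\mathbb R^{N-2}$.

*Existence of a saddle point.* Let $\nu\in\Delta$ be rational. By Lemma 1(b), for some $d$ the monomial $e^{d(x+\nu\cdot s)}$ occurs in $t_L\Phi_{LL}$ with positive coefficient. Then (4) gives
$$\lambda(s)\ge\nu\cdot s-K_\nu\quad\text{for all }s.$$
Every $\nu\in\Delta$ lies in the interior of the convex hull of finitely many rational points of $\Delta$. So $\lambda(s)-\nu\cdot s\to\infty$ as $|s|\to\infty$, and this function attains a minimum $S(\nu)$.

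*Nondegeneracy.* Suppose $\lambda''(s)$ is degenerate in a real direction $\theta\neq0$. By the growth just proved, $\lambda$ is not affine on any line. So $\lambda(s+z\theta)$ is an affine function of $z$ plus $cz^k+O(z^{k+1})$, with $c$ real and nonzero and $k\ge3$.

Proposition 3(2) gives $\operatorname{Re}\lambda(s+z\theta)\le\lambda(s+(\operatorname{Re}z)\theta)$ for small complex $z$. Thus $c\cos k\varphi\le c\cos^k\varphi$ for all $\varphi$. This fails at $\varphi=2\pi/k$ if $c>0$, and at $\varphi=\pi/k$ if $c<0$.

Hence $\lambda''$ is positive definite. The minimizer $s(\nu)$ is therefore unique and analytic in $\nu$, and $-S''=(\lambda'')^{-1}$. Define $A(\nu)$ and $p_m(\nu)$ by evaluating at $s(\nu)$.

*The integral.* Let $Z_d(s)$ be the coefficient of $e^{dx}$ in $F_g$, and take $s=s(\nu)$. Then
$$\frac{\mathrm{GW}_{g,d}(n)}{n!}=\frac1{(2\pi)^{N-2}}\int_{[-\pi,\pi]^{N-2}}Z_d(s+\mathrm i\theta)\,e^{-d\nu\cdot(s+\mathrm i\theta)}\,d\theta .$$

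By Lemma 1(b), the exponents occurring in $\Phi_{LL}$ include a point of $\mathbb Z^{N-1}$ together with all its lattice neighbours. So Proposition 4 applies at $(x,s+\mathrm i\theta)$ whenever $\operatorname{Re}x=-\lambda(s)$ and $(\operatorname{Im}x,\theta)\not\equiv0$ modulo $2\pi$. By §7, $\partial_x^3F_g$ is holomorphic at all these points.

Fix a small $\theta_0>0$. By compactness and Cauchy's estimate, there is $\delta>0$ with $Z_d(s+\mathrm i\theta)=O(e^{d(\lambda(s)-\delta)})$ for $|\theta|\ge\theta_0$. For $|\theta|\le\theta_0$ we transfer (12) and obtain, uniformly,
$$Z_d(s+\mathrm i\theta)\sim e^{d\lambda(s+\mathrm i\theta)}\sum_{j\ge0}\frac{b_{g,j}(s+\mathrm i\theta)}{\Gamma\big(\frac{5g+1-j}2\big)}\,d^{(5g-7-j)/2}.$$

Since $\nabla\lambda(s)=\nu$ and $\lambda''(s)$ is positive definite, Laplace's method gives the stated formula and its complete expansion. All estimates are uniform for $\nu$ in compact sets.

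The same argument applies to the descendant series of §7, where the $k$ additional derivatives produce the factor $d^k$. ∎

**Proof of the Corollary.** For $\beta<2\alpha$, apply Theorem A with $\nu_3=2-\beta/\alpha$, together with Stirling's formula.

The case $\beta=2\alpha$ concerns lines only. Put $a_d=\mathrm{GW}_{0,d}(4d,0)/(4d)!$. The first inequality in (5) holds coefficientwise. At $t_3=0$ it reads
$$4d\cdot4d(4d-1)\,a_d\ \ge\ 2\sum_{i+j=d}4i(4i-1)\,j^3a_ia_j\ \ge\ 12d\sum_{i+j=d}i^2j^2a_ia_j .$$
So $b_d=\frac3{16}d^2a_d$ satisfies $b_{i+j}\ge b_ib_j$. Also $b_1>0$ and $b_d\le K^d$. By Fekete's lemma, $a_d^{1/d}$ has a finite positive limit. ∎

## References

[B] A. Bondal, Representations of associative algebras and coherent sheaves, *Math. USSR Izv.* 34 (1990).

[D] B. Dubrovin, Painlevé transcendents in two-dimensional topological field theory, in *The Painlevé Property*, Springer, 1999.

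[DI] P. Di Francesco, C. Itzykson, Quantum intersection rings, in *The Moduli Space of Curves*, Birkhäuser, 1995.

[FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.

[GGI] S. Galkin, V. Golyshev, H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, *Duke Math. J.* 165 (2016).

[Gi] A. Givental, Gromov–Witten invariants and quantization of quadratic Hamiltonians, *Mosc. Math. J.* 1 (2001).

[GR] A. Gorodentsev, A. Rudakov, Exceptional vector bundles on projective spaces, *Duke Math. J.* 54 (1987).

[GTX] S. Guo, G. Tian, T. Xu, All-genus large-degree asymptotics for Gromov–Witten invariants of the projective plane, arXiv:2608.18883.

[Gu1] D. Guzzetti, Stokes matrices and monodromy of the quantum cohomology of projective spaces, *Comm. Math. Phys.* 207 (1999).

[Gu2] D. Guzzetti, The singularity of Kontsevich's solution for $QH^*(\mathbb{CP}^2)$, arXiv:math-ph/0301011.

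[I] H. Iritani, Convergence of Gromov–Witten potentials by localization, arXiv:2611.41362.

[K] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[KM] M. Kontsevich, Yu. Manin, Relations between the correlators of the topological sigma-model coupled to gravity, *Comm. Math. Phys.* 196 (1998).

[LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, Convergence and semisimplicity of big quantum cohomology of flag varieties, arXiv:2610.28418.

[N] P. Norbury, Stationary Gromov–Witten invariants of projective spaces, arXiv:1112.6400.

[P] L. Positselski, All strictly exceptional collections in $D^b_{coh}(\mathbb P^m)$ consist of vector bundles, arXiv:alg-geom/9507014.

[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, Relations on $\overline M_{g,n}$ via 3-spin structures, *J. Amer. Math. Soc.* 28 (2015).

[S] G. Sacchiero, Fibrati normali di curve razionali dello spazio proiettivo, *Ann. Univ. Ferrara* 26 (1980).

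[T] C. Teleman, The structure of 2D semi-simple field theories, *Invent. Math.* 188 (2012).

[TW] G. Tian, D. Wei, Asymptotics of enumerative invariants in $\mathbb{CP}^2$, arXiv:1609.06425.

[Ze] M. Zerner, Domaines d'holomorphie des fonctions vérifiant une équation aux dérivées partielles, *C. R. Acad. Sci. Paris* 272 (1971).

[Z1] A. Zinger, Some conjectures on the asymptotic behavior of Gromov–Witten invariants, arXiv:1610.02971.

[Z2] A. Zinger, Energy bounds and vanishing results for the Gromov–Witten invariants of the projective space, preprint, 2018.
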